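\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\eeproof}{\hspace{10pt}\ \hfill $\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\cro}{\operatorname{cr}}
\newcommand{\F}{\mathbb F}
\newcommand{\bG}{\mathbf G}
\newcommand{\bk}{\mathbf k}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\tr}{\mathsf T}

\begin{document}

\title[Recognizing Pfaffian Graphs]{Recognizing Pfaffian Graphs in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Pfaffian Matrix-Tree Theorem lists the spanning trees of a $3$-graph with
signs. When all edges share a vertex, the trees are the perfect matchings of an
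ordinary graph, and the signs can be removed exactly when this graph is Pfaffian
in the sense of Kasteleyn. We prove that Pfaffian graphs can be recognized, and
a Pfaffian orientation found, in deterministic polynomial time. More generally,
we compute in polynomial time all polynomial identities of bounded degree
satisfied by the perfect matchings of a graph. The proof rests on a theorem
about the coranks of alternating matrices with free diagonal blocks.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The classical expansion of the Pfaffian lists the perfect matchings of a graph,
each with a sign. Let $H$ be a graph with vertex set $V=\{1,\ldots,2n\}$ and
edge set $E$; multiple edges are allowed, but loops are not. Attach a variable
$x_e$ to each edge and put $x_U=\prod_{e\in U}x_e$ for $U\subset E$. Let
$X=X(x)$ be the alternating matrix whose entry $(i,j)$, for $i<j$, is the sum of
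the variables of the edges joining $i$ and $j$. Then
\begin{equation}\label{eq:pf}
\cP:=\Pf X=\sum_M(-1)^{\cro(M)}\,x_M~,
\end{equation}
where $M$ runs through the perfect matchings of $H$, and $\cro(M)$ is the number
of pairs of edges $\{i,k\},\{j,l\}$ of $M$ with $i<j<k<l$.

For example, the complete graph $K_4$ gives
$$\cP=x_{12}x_{34}-x_{13}x_{24}+x_{14}x_{23}~,$$
and the minus sign disappears if we replace $x_{13}$ by $-x_{13}$. A graph is
called \emph{Pfaffian} if the signs of some variables can be changed so that all
terms of \eqref{eq:pf} have the same sign. Such a choice is a \emph{Pfaffian
orientation}, and it reduces the counting of perfect matchings to the evaluation
of a determinant. Kasteleyn \cite{Ka} showed that planar graphs are Pfaffian.
The graph $K_{3,3}$ is not.

Formula \eqref{eq:pf} is a special case of the Pfaffian Matrix-Tree Theorem of
Masbaum and Vaintrob \cite{MV}, which lists the spanning trees of a $3$-graph.
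Unlike Kirchhoff's theorem, it counts the trees only when its signs can be
removed, and it was asked in \cite{CMSS,GdM} when this happens. For $3$-graphs
whose edges have a common vertex, this is the problem of recognizing Pfaffian
graphs. Whether that problem can be solved in polynomial time is a long-standing
question (see \cite{Th}). We answer it.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm which decides whether a given
graph is Pfaffian and, if it is, finds a Pfaffian orientation.
\end{theorem}

This was known for bipartite graphs \cite{RST,Mc} and for some classes close to
them. For arbitrary graphs, the best result was the recent randomized algorithm
of Pant and Singh \cite{PS}.

We deduce Theorem~\ref{thm:main} from a more general statement. A polynomial
$\varphi$ in variables $\chi_e$, $e\in E$, has a value $\varphi(M)$ on every
perfect matching, obtained by putting $\chi_e=1$ for $e\in M$ and $\chi_e=0$
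otherwise. Call $\varphi$ an \emph{identity} of $H$ if all these values are
zero. Since $\cro$ is a quadratic polynomial, being Pfaffian amounts to having a
certain kind of quadratic identity over $\F_2$.

\begin{theorem}\label{thm:ident}
Fix an integer $d$ and a prime field $\F_0$. A basis of the space of identities
of degree at most $d$ over $\F_0$ of a given graph can be computed in
deterministic polynomial time.
\end{theorem}

The case $d=1$ follows from Lov\'asz's work on the matching lattice \cite{Lo2}.
Theorem~\ref{thm:ident} also settles the question about signs for a larger class
of $3$-graphs.

\begin{theorem}\label{thm:3graphs}
Fix an integer $c$. For $3$-graphs in which some set of $c$ vertices meets every
edge, one can decide in deterministic polynomial time whether the signs in the
Pfaffian Matrix-Tree Theorem can be removed.
\end{theorem}

Let us describe the algorithm behind these results. The polynomial $\varphi$ is
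an identity exactly when
\begin{equation}\label{eq:Pphi}
\cP_\varphi=\sum_M\varphi(M)\,(-1)^{\cro(M)}\,x_M
\end{equation}
is zero, and $\cP_\varphi$ is easy to evaluate at any point. We first find a
point $a$ at which certain small submatrices of $X^{-1}$ have their generic
ranks. Then we evaluate $\cP_\varphi$ at points which differ from $a$ in fewer
than $K$ coordinates, where $K$ depends only on $d$. The work lies in proving
that these evaluations suffice.

The constant $K$ comes from Ramsey's theorem and a compactness argument. It is
computable, but we give no bound for it, so the exponent of the running time is
not explicit. We obtain no structural description of Pfaffian graphs, and we do
not treat arbitrary $3$-graphs.

In Section~\ref{sec:back} we discuss the connection with spanning trees and
review earlier work. In Section~\ref{sec:block} we introduce block matrices and
state our Corank Theorem, which is proved in Section~\ref{sec:proof}.
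Theorem~\ref{thm:ident} is derived from it in Section~\ref{sec:ident}. Finally,
Section~\ref{sec:appl} contains the proofs of Theorems~\ref{thm:main} and
\ref{thm:3graphs} and an application to matchings with a congruence condition.

\section{Spanning trees, signs, and Pfaffian orientations}\label{sec:back}

This section gives the background of the problem. Of its contents, only
formula \eqref{eq:mv} is used later, in Section~\ref{sec:3graphs}.

Let $\Gamma$ be a $3$-graph with vertices $1,\ldots,m$, where $m$ is odd. Fix a
vertex $p$, take basis vectors $v_j$ for $j\ne p$, and put $v_p=0$. To an edge
$e=\{i<j<k\}$ associate the two-vector
$$\omega_e=v_i\wedge v_j+v_j\wedge v_k+v_k\wedge v_i~.$$
The theorem of \cite{MV} says that the Pfaffian of $\sum_ey_e\omega_e$ is the sum
of the monomials $\varepsilon(T)\,y_T$ over the spanning trees $T$ of $\Gamma$,
with $\varepsilon(T)=\pm1$. Thus, for a spanning tree,
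\begin{equation}\label{eq:mv}
\bigwedge_{e\in T}\omega_e=\varepsilon(T)\bigwedge_{j\neq p}v_j~.
\end{equation}
In \cite{MV} these signs have a topological meaning: at Milnor's triple linking
numbers, the square of the Pfaffian is a coefficient of the Alexander-Conway
polynomial. For counting they are an obstacle. Following Goodall and de Mier
\cite{GdM}, call $\Gamma$ \emph{$3$-Pfaffian} if they can be made equal by
changing the signs of some $y_e$. If every edge contains $p$, the spanning trees
are the perfect matchings of the graph obtained by removing $p$ from the edges,
and $\Gamma$ is $3$-Pfaffian exactly when that graph is Pfaffian
\cite{CMSS,GdM}.

For bipartite graphs, the recognition problem is P\'olya's permanent problem and
is equivalent to detecting an even directed cycle \cite{VY}. Little \cite{Li}
characterized the Pfaffian bipartite graphs by a forbidden subgraph. The
polynomial-time algorithm came from the structure theorem of Robertson, Seymour
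and Thomas \cite{RST} and McCuaig \cite{Mc}. Near-bipartite graphs were treated
in \cite{FL,ML}. For general graphs no such structure theorem is known, and
there are infinitely many minimal non-Pfaffian graphs \cite{NT}. Vazirani and
Yannakakis \cite{VY} placed the problem in $\mathsf{coNP}$, and Pant and Singh
\cite{PS} in $\mathsf{coRP}$. Our proof does not use the bipartite case.

Several ideas in our argument have a history. Testing a Pfaffian by substitution
is due to Lov\'asz \cite{Lo1}, and replacing a random point by one which
maximizes suitable ranks is the idea of Geelen's matching algorithm \cite{Ge}.
Shifting a polynomial so that it acquires a monomial of small support is the
method of rank concentration of Agrawal, Saha and Saxena \cite{ASS}. The closest
deterministic identity test we know is that of Chatterjee, Ghosh, Gurjar and Raj
\cite{CGGR}, for equality of the principal minors of two matrices. The only
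result on matchings that we import is the path-matching theorem of Cunningham and
Geelen \cite{CG}, stated in Section~\ref{sec:regular}.

\section{Block matrices}\label{sec:block}

\subsection{Basic definitions}\

Let $\F$ be an algebraically closed field and let
$J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. A \emph{block
matrix} on a finite set $S$ is an alternating matrix $G$ with rows and columns
indexed by $S\times\{1,2\}$. For $A,B\subset S$, let $G_{A,B}$ be the submatrix
formed by the rows of $A$ and the columns of $B$, and put $G_A=G_{A,A}$. We write
$t$ for $\{t\}$ and $A+t$ for $A\cup\{t\}$. The component of a vector $u$ at $t$
is a vector $u_t$ with two coordinates.

Given scalars $z_t$, $t\in S$, let $Z$ be the block diagonal matrix with blocks
$z_tJ$. We call $G+Z$ a \emph{completion} of $G$. Its \emph{corank} is the
dimension of its kernel.

Now let the $z_t$ be indeterminates, and let $\Omega$ be an algebraic closure of
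$\F(z_t:t\in S)$. For $Q\subset S$ with complement $\bar Q$, define
$$G^Q=G_Q-G_{Q,\bar Q}\,(G_{\bar Q}+Z_{\bar Q})^{-1}\,G_{\bar Q,Q}~.$$
This is a block matrix on $Q$ whose entries depend on the $z_t$ with $t\notin Q$.
We say that it is obtained by \emph{eliminating} $\bar Q$. Its submatrices are
denoted $G^Q_{A,B}$ and $G^Q_A$. Transcendence degrees and polynomial relations
are taken over $\F$ unless another field is named.

\begin{lemma}\label{lem:elim}\

(i) Let $t\notin Q$ and $\bG=G^{Q+t}$. Write $\bG_t=gJ$ and $s=(z_t+g)^{-1}$.
Then $s$ is transcendental over the entries of $\bG$, and
\begin{equation}\label{eq:elim}
G^Q=\bG_Q+s\,\bG_{Q,t}\,J\,\bG_{t,Q}~.
\end{equation}

(ii) If $T\subset Q\subset Q'$, every relation among the entries of $G^Q_T$ holds
for $G^{Q'}_T$. If the entries of the two matrices have the same transcendence
degree, they satisfy the same relations.

(iii) Let $F$ be disjoint from $Q$. The matrix obtained by stacking the matrices
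$G^{Q+t}_{t,Q}$, $t\in F$, is the product of an invertible matrix and
$G^{Q\cup F}_{F,Q}$.

(iv) If $G^Q$ has a completion of corank at least $k$ over $\Omega$, then $G$ has
one over $\F$.
\end{lemma}

\proof
Schur complements can be taken in stages, and $J^{-1}=-J$; this gives (i).
Putting $s=0$ in \eqref{eq:elim} gives the first part of (ii), by induction on
$|Q'\setminus Q|$. The second part holds because nested prime ideals of equal
dimension coincide.

For (iii), let $\Xi$ solve $(G^{Q\cup F}_F+Z_F)\,\Xi=G^{Q\cup F}_{F,Q}$.
Eliminating all blocks of unknowns but one gives
$(G_t^{Q+t}+z_tJ)\,\Xi_t=G^{Q+t}_{t,Q}$, which proves the claim. For (iv), a
Schur complement has the same corank as the whole matrix. So $G$ has the required
completion over $\Omega$, and hence over $\F$ by the Nullstellensatz.
\eeproof

\subsection{Completions of large corank}\

We want to know when a large block matrix has a completion of large corank. This
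is always so after discarding some indices.

\begin{lemma}\label{lem:subset}
Let $k\ge2$ be even, and let $G$ be a block matrix over an algebraically closed
field on a set $M$ of size $\binom k2$. There is a subset $M'\subset M$ such that
$G_{M'}$ has a completion of corank at least $k$.
\end{lemma}

\proof
Identify $M$ with the set of pairs $i<j$ in $\{1,\ldots,k\}$, and let $N$ be the
$k$-dimensional space of vectors $u$ of the form $u_{ij}=(v_i,v_j)$. Choose an
alternating matrix $A_0$ with kernel $N$. The alternating matrices of corank $k$
form a smooth variety, whose tangent space at $A_0$ consists of the alternating
forms vanishing on $N\times N$. The restriction of $Z$ to $N$ is
$\sum z_{ij}\,v_i\wedge v_j$, which is an arbitrary alternating form. Hence the
map $(A,z)\mapsto A-Z$, where $A$ has corank $k$, has surjective differential at
$(A_0,0)$. So a dense set of matrices $G$ have a completion of corank $k$.

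For a point $((r_t:s_t))_t$ of $(\mathbb P^1)^M$, consider the linear equations
$$r_tJu_t+s_t(Gu)_t=0\qquad(t\in M)~.$$
The set of $G$ for which, at some point, the solution space has dimension at
least $k$ is closed, because $(\mathbb P^1)^M$ is complete. It is dense, so it
contains every $G$. If $s_t=0$, the equation at $t$ says $u_t=0$. Thus the
solution space is the kernel of a completion of $G_{M'}$, where
$M'=\{t:s_t\neq0\}$.
\eeproof

In general one cannot take $M'=M$, however large $M$ is. For example, let
$G_{t,t+1}=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ and let the
other blocks above the diagonal be zero. Every completion then has corank at most
$2$. In this example the block $G_{1,3}$ vanishes, but becomes non-zero when the
index $2$ is eliminated. We shall show that jumps in rank of this kind are the
only obstruction.

\begin{definition}\rm
A block matrix $G$ on $S$ is \emph{$K$-stable} if
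$$\rk G^Q_{A,B}=\rk G_{A,B}$$
for all disjoint $A,B\subset S$ of size at most $K$ and all $Q\supset A\cup B$.
\end{definition}

\begin{theorem}[{\bf Corank Theorem}]\label{thm:corank}
For every $k$ there is an integer $K=K(k)$ with the following property. Every
$K$-stable block matrix over an algebraically closed field, on a set of size at
least $K$, has a completion of corank at least $k$.
\end{theorem}

\begin{remark}\rm
It suffices to have the statement for sets of size exactly $K$, since the other
indices can be eliminated. For given $k$ and $K$, this is a sentence in the
decidable theory of algebraically closed fields. So $K(k)$ can be found by
search.
\end{remark}

\section{Proof of the Corank Theorem}\label{sec:proof}

Throughout this section, we assume that the theorem fails for some $k$, so that
there is a counterexample $(\F,S,G)$ for every $K$. We shall show that, apart
from a fixed finite set of indices, discarding indices and eliminating them lead
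to matrices with the same relations. Lemma~\ref{lem:subset} will then give a
contradiction.

\subsection{Homogeneous sets}\

Order each $S$ arbitrarily. We write $A<B$ if every element of $A$ precedes every
element of $B$. Let $L$, $\{t\}$ and $R$ be disjoint subsets of $Q$. The triple
$(L,t,R)$ is \emph{isotropic} in $G^Q$ if
$$u^\tr G^Q_{L+t,t}\,u_t=0\quad\text{for every $u$ with}\quad
u^\tr G^Q_{L+t,R}=0~.$$
The \emph{profile} of $Q$ consists of the following data, where $Q$ is identified
with $\{1,\ldots,|Q|\}$ by its order:
\begin{itemize}
\item the ranks of all matrices $G^Q_{A,B}$;
\item the transcendence degree of every set of entries of $G^Q$;
\item the list of isotropic triples.
\end{itemize}
There are finitely many profiles of each size. By Ramsey's theorem and K\"onig's
lemma, there is a sequence of profiles $\pi_0,\pi_1,\ldots$ with the following
property. For every $N$, some $N$-stable counterexample has a subset
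$I\subset S$ of size $N$ in which every $Q\subset I$ has profile $\pi_{|Q|}$.

From now on, all indices are chosen in such a set $I$. Each argument uses
finitely many of them, placed in a prescribed order, and $N$ is understood to be
large enough to accommodate them. The numbers we define depend only on the
sequence $(\pi_j)$.

A set $T$ of size $n$ has $n+1$ \emph{gaps}: the intervals before, between and
after its elements. For $Q\supset T$, the transcendence degree of $G^Q_T$ depends
only on the numbers of elements of $Q$ in these gaps. By
Lemma~\ref{lem:elim}(ii), it does not increase when these numbers increase. Let
$h(n)$ be its minimum, and say that $T$ is \emph{deep} in $Q$ if the minimum is
attained. This happens as soon as every gap contains sufficiently many elements
of $Q$. Again by Lemma~\ref{lem:elim}(ii):
\begin{equation}\label{eq:deep}
\begin{split}
&\text{if $T$ is deep in $Q$ and $Q\subset Q'$,}\\
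&\text{then $G^Q_T$ and $G^{Q'}_T$ satisfy the same relations.}
\end{split}
\end{equation}
Any two patterns of gaps have a common enlargement. So the transcendence degrees
and isotropic triples in $G^Q_T$ are the same for all deep $T$ of size $n$.

We need a variant in which one gap stays empty. Let $B^-<t<i<B^+$, with
$|B^-|=p$ and $|B^+|=q$, and put $T=B^-\cup B^++t+i$. Consider the sets
$Q\supset T$ which have no element between $t$ and $i$. Call such a set
\emph{full} if it minimizes the transcendence degree of $G^Q_T$ among them. As
before, this happens as soon as the other gaps contain sufficiently many
elements, and all full sets give the same data on $T$.

For full $Q$, let $\alpha(p,q)$ be the transcendence degree of the block
$G^Q_{t,i}$ over the entries of $G^Q_T$ outside the blocks $(t,i)$ and $(i,t)$.
Enlarging $B^-$ or $B^+$ enlarges the base field, so $\alpha(p,q)$ does not
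increase with $p$ or $q$. Let $\alpha\in\{0,\ldots,4\}$ be its minimum; it is
attained for all large $p$ and $q$.

\subsection{Ranks}\

Let $\rho(p,f,q)$ be the rank of $G^Q_{F,P\cup R}$, where $P<F<R$ have sizes
$p,f,q$. By stability it does not depend on $Q$. Put
$$r(f,q)=\rho(0,f,q)=\rho(f,q,0)~,$$
the last equality coming from antisymmetry. Rank is a submodular function of the
rows and of the columns, so $\rho$ is non-decreasing and concave in each
argument. In particular:
\begin{equation}\label{eq:grow}
\begin{split}
&\text{when an argument is raised by one, $\rho$ grows by at least one,}\\
&\text{unless it has already reached its final value.}
\end{split}
\end{equation}
Hence $\rho$ is constant in $p$, and in $q$, from $2f$ onwards. We write $\infty$
for such arguments.

The functions $r(f,\infty)$, $r(\infty,f)$ and $\rho(\infty,f,\infty)$ are
concave in $f$, with increments in $\{0,1,2\}$. Denote their eventual increments
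by $\sigma^+$, $\sigma^-$ and $\sigma$. If the eventual increment is $2$, the
function equals $2f$. Clearly $\sigma\ge\sigma^+$. Reversing the order
interchanges $\sigma^+$ and $\sigma^-$ and preserves $h$ and $\alpha$, so we may
assume $\sigma^+\le\sigma^-$.

Fix $b$ such that $r(f+1,\infty)-r(f,\infty)=\sigma^+$ for $f\geq b$. Below, $L$
and $R_0$ denote sets of sizes $b$ and $2b+2$. If $L<t<R$ and $R_0\subset R$, the
matrices $G^Q_{L+t,R_0}$ and $G^Q_{L+t,R}$ have the same left kernel. On this
kernel, the map $u\mapsto u_t$ has rank $2-\sigma^+$.

Call the sequence of profiles \emph{isotropic} if the triple $(L,t,R_0)$ is
isotropic when $L<t<R_0$ and $L\cup R_0+t$ is deep. Otherwise no such deep triple
is isotropic.

\begin{lemma}\label{lem:iso}
If $\sigma^+=1$ and the sequence of profiles is isotropic, then $\sigma=2$.
\end{lemma}

\proof
Suppose that $\sigma=1$. We construct a completion of corank at least $k$, which
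is a contradiction.

Choose $f$ with $\rho(\infty,f,\infty)-\rho(\infty,f-1,\infty)=1$. Take sets
$$L<F_1<\cdots<F_k<R_0~,\qquad |F_j|=f~.$$
Let $Q$ consist of these sets and sufficiently many further elements in each gap
of $L\cup R_0$. In the middle gap, place the further elements both before $F_1$
and after $F_k$, and none in between. Write $\bG=G^Q$, and let $R$ be the part of
$Q$ after $F_k$.

Fix $j$ and put $F=F_j$. The dimension of the left kernel of
$\bG_{F,Q\setminus F}$ drops by one when any index is removed from the rows. So
this kernel contains a vector $u^j$ with $u^j_t\ne0$ for all $t\in F$. We claim
that
\begin{equation}\label{eq:par}
(u^j)^\tr\,\bG_{F,t}\,u^j_t=0\qquad(t\in F)~.
\end{equation}

Let $A=L\cup F$, and let $\cU$ be the left kernel of $\bG_{A,R}$. It contains
$u^j$, extended by zero. Fix $t\in F$. Since $\sigma^+=1$, we have
$u_t=\mu(u)\beta$ on $\cU$, for a vector $\beta\neq0$ and a linear form
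$\mu\ne0$. The left kernel of $\bG_{A-t,R}$ is $\ker\mu$. By \eqref{eq:elim}, the
left kernel of $G^{Q-t}_{A-t,R}$ is isomorphic to the kernel of the map
\begin{equation}\label{eq:pencil}
u\longmapsto u^\tr\bG_{A,t}+z_t\,u_t^\tr J
\end{equation}
on $\cU$, after adjoining $z_t$ to the scalars. By stability the two kernels have
the same dimension, so \eqref{eq:pencil} has rank one.

Choose $\beta'$ with $\beta^\tr J\beta'=1$, and evaluate \eqref{eq:pencil} on
$\beta$ and $\beta'$. We get the linear forms $\phi(u)=u^\tr\bG_{A,t}\beta$ and
$\psi(u)+z_t\mu(u)$, where $\psi(u)=u^\tr\bG_{A,t}\beta'$. They are linearly
dependent, and $z_t$ is transcendental over the entries of $\bG$. Hence
$\phi\wedge\mu=0$, that is, $\phi$ is a multiple of $\mu$. Now $\cU$ contains a
vector supported on $L+t$ on which $\mu$ is non-zero, and $\phi$ vanishes on it
by isotropy. So $\phi=0$, which proves \eqref{eq:par}.

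Equation \eqref{eq:par} says that $(u^j)^\tr\bG_{F,t}$ is a multiple of
$(u^j_t)^\tr J$. We can therefore choose the diagonal blocks at $F_j$ so that
$u^j$ lies in the kernel of the completion. The vectors $u^1,\ldots,u^k$ have
disjoint supports, so this can be done for all of them at once. By
Lemma~\ref{lem:elim}(iv), $G$ has a completion of corank at least $k$.
\eeproof

\subsection{The growth of $h$}\

The next proposition is the main step. When an index $t$ is eliminated, any
freedom in the block $(i,t)$ passes to the whole of row $i$, and different
indices $t$ move this row in independent directions.

\begin{proposition}\label{prop:growth}
There is a constant $C$ such that, for all $n$,
$$h(n+1)-h(n)\ge\alpha n-C~.$$
\end{proposition}

\proof
We may assume that $n$ is large. Take
$$T^-<F<i<T^+~,\qquad T=T^-\cup T^+~,\qquad |T|=n~;$$
the sizes of the three sets will be specified below. Choose $Q\supset T+i$
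disjoint from $F$, with no element between the first element of $F$ and $i$, and
with sufficiently many elements in every gap of $T+i$. Then $T$ and $T+i$ are
deep in $Q$, and for each $t\in F$ the set $Q+t$ is full for $T+t+i$. Let $R$ be
the part of $Q$ after $F$.

Let $\bk\subset\Omega$ be the algebraic closure of the field generated over $\F$
by the entries of $G^Q_T$, and put $\xi=G^Q_{i,T}$. Let $\mathcal D$ be the
$\Omega$-space of matrices $D\xi$, where $D$ runs through the $\bk$-derivations
from $\bk(\xi)$ to $\Omega$. Since $\bk$ is perfect, $\dim\mathcal D$ is the
transcendence degree of $\xi$ over $\bk$. Hence
\begin{equation}\label{eq:D}
\dim\mathcal D\le h(n+1)-h(n)~.
\end{equation}

Fix $t\in F$, write $\bG=G^{Q+t}$, and put $W_t=\bG_{t,Q}$. A vertical bar will
denote restriction to a set of columns. Let $\bk_t$ be the algebraic closure of
the field generated over $\F$ by $z_t$ and the entries of $\bG_{T+t+i}$ outside
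the blocks $(t,i)$ and $(i,t)$. By \eqref{eq:elim}, we have $\bk\subset\bk_t$ and
$$\xi=\bG_{i,T}+s\,\bG_{i,t}\,J\,W_t|_T~.$$
On the right-hand side, everything except $\bG_{i,t}$ lies in $\bk_t$. The block
$\bG_{i,t}$ has transcendence degree at least $\alpha$ over $\bk_t$. So its
images under $\bk_t$-derivations form a space $\mathcal E_t$ of $2\times2$
matrices of dimension at least $\alpha$, and
\begin{equation}\label{eq:spread}
YJ\,W_t|_T\in\mathcal D\qquad\text{for all }Y\in\mathcal E_t~.
\end{equation}
Let $W$ be the matrix obtained by stacking the $W_t$, $t\in F$. By
Lemma~\ref{lem:elim}(iii), its ranks on any set of columns are those of
$G^{Q\cup F}_{F,Q}$, and so are given by $\rho$. There are three cases.

\medskip\noindent\emph{Case 1: $\sigma^+=2$.}
Then also $\sigma^-=2$, so $r(f,\infty)=r(\infty,f)=2f$. We claim that
$r(f,f)\ge2f-1$ for all $f$. If this holds for $f$, then \eqref{eq:grow} gives
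$r(f+1,f)=2f$ and then $r(f+1,f+1)\geq2f+1$. So the claim follows by induction,
and one more use of \eqref{eq:grow} gives $r(f,f+1)=2f$.

Take $T=T^+$ and $|F|=n-1$. The rows of $W|_T$ are linearly independent, so
\eqref{eq:spread} gives $\dim\mathcal D\ge\alpha(n-1)$.

\medskip\noindent\emph{Case 2: $\sigma^+=0$.}
Take $L\subset T^-$ and $R_0\subset T^+$. The left kernel of $\bG_{L+t,R_0}$ is
defined over $\bk_t$ and annihilates $\bG_{L+t,i}$, and on it $u_t$ takes all
values. So the entries of $\bG_{t,i}$ lie in $\bk_t$. Hence $\alpha=0$, and there
is nothing to prove.

\medskip\noindent\emph{Case 3: $\sigma^+=1$.}
Take $L\subset T^-$, $R_0\subset T^+$ and $|F|=n$. For each $t\in F$, choose a
vector $u=(\gamma,\beta_t)$ in the left kernel of $\bG_{L+t,R_0}$, with
$u_t=\beta_t\ne0$, defined over the field generated by $\F$ and the entries of
this matrix. If the sequence of profiles is not isotropic, choose it so that
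$u^\tr\bG_{L+t,t}\,u_t\neq0$. We have
\begin{equation}\label{eq:rel}
\gamma^\tr\bG_{L,R}+\beta_t^\tr\bG_{t,R}=0~.
\end{equation}
In particular, $\bG_{i,t}\beta_t$ has entries in $\bk_t$, so $Y\beta_t=0$ for
$Y\in\mathcal E_t$. Thus $Y=v\,\beta_t^\tr J$ for a column vector $v$, and
$$YJW_t=-v\,w_t~,\qquad\text{where }w_t=\beta_t^\tr W_t~.$$
Let $\delta$ be the dimension of the span of the rows $w_t|_T$, $t\in F$.
Applying \eqref{eq:spread} to $\delta$ independent rows, we get
$\dim\mathcal D\ge\alpha\delta$. It remains to show that $\delta\geq n-4b-2$ for
a suitable choice of $T^-$ and $T^+$.

Let $\mathcal B$ be the row space of $G^Q_{L,R}$. It does not depend on $t$ and
has dimension at most $2b$. By \eqref{eq:elim} and \eqref{eq:rel},
$$\gamma^\tr G^Q_{L,R}=\eta_t^\tr\,W_t|_R~,\qquad\text{where }
\eta_t^\tr=-\beta_t^\tr+s\,\gamma^\tr\bG_{L,t}J~.$$
So $\eta_t^\tr W_t|_R\in\mathcal B$. The vector $\eta_t$ is non-zero, because $s$
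is transcendental over the entries of $\bG$. Moreover
$$\eta_t^\tr J\beta_t=-s\,\gamma^\tr\bG_{L,t}\beta_t
=-s\,u^\tr\bG_{L+t,t}\,u_t~.$$
Since $L\cup R_0+t$ is deep in $Q+t$, the vector $\eta_t$ is a multiple of
$\beta_t$ exactly when the sequence of profiles is isotropic.

Suppose it is not isotropic, and take $T^-=L$. As $\beta_t$ and $\eta_t$ form a
basis, both rows of $W_t|_R$ lie in $\mathcal B+\Omega\,w_t|_R$. Restricting to
$T^+$ gives $r(n,n-b)\le2b+\delta$. Now $r(n,\infty)\geq n$, so
$r(n,n-b)\ge n-b$ by \eqref{eq:grow}. Hence $\delta\geq n-3b$.

Suppose it is isotropic, and take $T^+=R_0$, so that $|T^-|=p=n-2b-2$. Now
$w_t|_R\in\mathcal B$ for all $t$. Let $\mathcal L$ be the $n$-dimensional space
of vectors on $F$ whose component at each $t$ is a multiple of $\beta_t$, and let
$\mathcal K$ be the left kernel of $W|_R$. Then
$$\dim(\mathcal L\cap\mathcal K)\ge n-2b~,\qquad
\dim\mathcal K=2n-r(n,\infty)\le n~.$$
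So $\mathcal L\cap\mathcal K$ has codimension at most $2b$ in $\mathcal K$. The
image of $\mathcal K$ under $W|_{T^-}$ has dimension
$\rho(p,n,\infty)-r(n,\infty)$. We have $r(n,\infty)\le n+b$, while
$\rho(\infty,n,\infty)=2n$ by Lemma~\ref{lem:iso}. By \eqref{eq:grow}, the
dimension of the image is at least $\min(p,n-b)=p$. The image of $\mathcal L$ is
spanned by the $w_t|_{T^-}$, so $\delta\geq p-2b=n-4b-2$.

\medskip
In each case, the proposition follows from \eqref{eq:D}.
\eeproof

\subsection{End of the proof}\

Let $B^-<t<i<B^+$, where $B^-$ and $B^+$ are so large that
$\alpha(|B^-|,|B^+|)=\alpha$. Put $B=B^-\cup B^+$ and $n=|B|$. Choose $Q$ full
for $B+t+i$ and such that $B$, $B+t$ and $B+i$ are deep in it. Adjoin to $G^Q_B$
first the other entries of $G^Q_{B+t}$, then those of $G^Q_{B+i}$, and finally
the block $G^Q_{t,i}$. This gives
\begin{equation}\label{eq:second}
h(n+2)\ \le\ \operatorname{trdeg}G^Q_{B+t+i}\ \le\ 2h(n+1)-h(n)+\alpha~.
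\end{equation}
So the integers $h(n+1)-h(n)-\alpha n$ do not increase for large $n$. By
Proposition~\ref{prop:growth} they are bounded below, and hence eventually
constant. Fix $B^-$ and $B^+$ so large that they are constant from $n=|B|$
onwards. Then
\begin{equation}\label{eq:quad}
h(n+m)=h(n)+m\bigl(h(n+1)-h(n)\bigr)+\alpha\binom m2\qquad(m\geq0)~.
\end{equation}
In particular, equality holds throughout \eqref{eq:second}. Thus $B+t+i$ is deep
in $Q$, although $Q$ has no element between $t$ and $i$. By \eqref{eq:deep}, the
block $(t,i)$ still has transcendence degree $\alpha$ over the other entries when
elements are added to $Q$ in any gap.

Let $Q_0$ be the set $Q$ just used, without $t$ and $i$. Let $M$ be a set of any
size $m$, placed where $t$ and $i$ were. In $G^{Q_0\cup M}_{B\cup M}$, the
entries on $B$ have transcendence degree $h(n)$. Each element of $M$ adds at most
$h(n+1)-h(n)$, and each pair of elements adds at most $\alpha$. Comparing with
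\eqref{eq:quad}, we see that $B\cup M$ is deep in $Q_0\cup M$. The same applies
to every subset $M'\subset M$. By \eqref{eq:deep},
\begin{equation}\label{eq:same}
G^{Q_0\cup M'}_{M'}\ \text{ and }\ G^{Q_0\cup M}_{M'}\
\text{ satisfy the same relations.}
\end{equation}

The size of $Q_0$ does not depend on $m$. Choose an even $k'\geq k+2|Q_0|$ and
take $m=\binom{k'}2$. By Lemma~\ref{lem:subset}, there is $M'\subset M$ such that
the second matrix in \eqref{eq:same} has a completion of corank at least $k'$,
over the algebraic closure of the field generated by $\F$ and its entries. By
\eqref{eq:same}, an isomorphism of fields over $\F$ carries the second matrix to
the first, so the first has such a completion too.

Extend this completion arbitrarily to $G^{Q_0\cup M'}$. The rows of $Q_0$ impose
at most $2|Q_0|$ further conditions on its kernel vectors, so the corank is at
least $k$. By Lemma~\ref{lem:elim}(iv), $G$ has a completion of corank at least
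$k$. This contradiction proves Theorem~\ref{thm:corank}.
\eeproof

\section{Identities of perfect matchings}\label{sec:ident}

We return to a graph $H$ and its matrix $X$. Let $\F$ be the algebraic closure of
the prime field $\F_0$. We assume that $H$ has a perfect matching, since
otherwise every polynomial is an identity.

\subsection{Regular points}\label{sec:regular}\

For disjoint sets $A,B\subset V$ of equal size, let $\Delta_{A,B}$ be the minor
of $X$ obtained by deleting the rows in $B$ and the columns in $A$. By Jacobi's
formula, the minor of $X^{-1}$ with rows $A$ and columns $B$ is
$\pm\Delta_{A,B}/\det X$.

\begin{definition}\rm
A point $a\in\F^E$ is \emph{$r$-regular} if every $\Delta_{A,B}$ with
$0\le|A|=|B|\le r$ which is a non-zero polynomial over $\F$ is non-zero at $a$.
\end{definition}

A \emph{perfect path-matching} from $A$ to $B$ consists of $|A|$ disjoint paths
from $A$ to $B$, together with a perfect matching of the vertices not on these
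paths. Cunningham and Geelen \cite{CG} proved that $\Delta_{A,B}$ is a non-zero
polynomial in characteristic zero if and only if a perfect path-matching exists,
and that one can be found in deterministic polynomial time. (They assume that $A$
and $B$ span no edges. Such edges do not occur in $\Delta_{A,B}$ and may be
deleted.)

\begin{lemma}\label{lem:regular}
For fixed $r$, an $r$-regular point can be found in deterministic polynomial
time. Its coordinates lie in $\mathbb Q$ if $\F_0=\mathbb Q$, and in a finite
field of polynomial size otherwise.
\end{lemma}

\proof
If $\Delta_{A,B}$ is non-zero over $\F$, it is non-zero over $\mathbb Z$, so
there is a perfect path-matching. Put $x_e=1$ on its edges and $x_e=0$ elsewhere.
The submatrix then splits into a triangular block for each path and a block $J$
for each remaining edge, so $\Delta_{A,B}=\pm1$ at this point. Thus we can list
the relevant non-zero minors $\Delta_1,\ldots,\Delta_N$, where $N$ is polynomial
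in $|V|$, together with points $a_j\in\{0,1\}^E$ such that
$\Delta_j(a_j)\ne0$.

Work in $\mathbb Q$, or in an extension of $\F_0$ with more than $|V|N^2$
elements, constructed by exhaustive search. By Lagrange interpolation, find a
polynomial curve $a(\tau)$ of degree less than $N$ through all the $a_j$. The
product of the $\Delta_j(a(\tau))$ is a non-zero polynomial of degree less than
$|V|N^2$. Trying $|V|N^2$ values of $\tau$ yields a regular point.
\eeproof

\subsection{The test}\

Since $\chi_e^2=\chi_e$ on matchings, we may write
$\varphi=\sum_{|U|\le d}\varphi_U\prod_{e\in U}\chi_e$. Put
$\theta_e=x_e\,\partial/\partial x_e$ and $\theta_U=\prod_{e\in U}\theta_e$. Then
\eqref{eq:Pphi} becomes
\begin{equation}\label{eq:theta}
\cP_\varphi=\sum_{|U|\le d}\varphi_U\,\theta_U\cP~.
\end{equation}
Denote by $\mathbf 1_S\in\F^E$ the indicator vector of $S\subset E$.

\begin{theorem}\label{thm:test}
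Let $K=K(2d+2)$ and let $a$ be a $2K$-regular point. A polynomial $\varphi$ of
degree at most $d$ is an identity of $H$ if and only if
$\cP_\varphi(a+\mathbf 1_S)=0$ for all $S\subset E$ with $|S|<K$.
\end{theorem}

\proof
Suppose that $\cP_\varphi\ne0$. Choose a monomial $y_S$ of least degree in
$\cP_\varphi(a+y)$, and let $c\neq0$ be its coefficient. For $y$ supported on $S$
we have
\begin{equation}\label{eq:mono}
\cP_\varphi(a+y)=c\,y_S~.
\end{equation}
So it is enough to prove that $|S|<K$. The set $S$ is contained in a perfect
matching, so its edges are disjoint. Identify the set of their ends with
$S\times\{1,2\}$, the smaller end first. Let $N$ be the matrix of the inclusion
of this set in $V$, and put
$$G=N^\tr X(a)^{-1}N~.$$
This is a block matrix on $S$. We show that it is $K$-stable and that its
completions have corank at most $2d$. Then $|S|<K$ by
Theorem~\ref{thm:corank}.

Put $z_e=-1/y_e$ for $e\in S$, so that $X(a+y)=X(a)+NZ^{-1}N^\tr$ for $y$
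supported on $S$. By the Woodbury formula, $G^Q$ is the submatrix of
$X(a+y)^{-1}$ on the ends of $Q$, where $y$ has indeterminate coordinates on
$S\setminus Q$ and is zero elsewhere. So the rank of $G^Q_{A,B}$ lies between the
rank of $G_{A,B}$ and the generic rank of the corresponding submatrix of
$X^{-1}$. For disjoint $A$ and $B$ of size at most $K$, these two ranks agree by
regularity. Hence $G$ is $K$-stable.

Next, let $x'$ be the vector with coordinates $a_e$ for $e\in S$ and $x_e$ for
$e\notin S$, and consider the alternating matrix
$$\widetilde X=\begin{pmatrix}X(x')&N\\-N^\tr&Z\end{pmatrix}.$$
For a multilinear polynomial $g(x)$, let $\tilde g$ be the result of substituting
$x_e=a_e-1/z_e$ for $e\in S$ and multiplying by $\prod_{e\in S}z_e$. This is a
polynomial in the $z_e$ and the remaining $x_e$. Taking the Schur complement of
$Z$ gives $\Pf\widetilde X=\widetilde\cP$. For $e\in S$ one checks that
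$$\widetilde{\theta_eg}=(1-a_ez_e)
\Bigl(1-z_e\frac{\partial}{\partial z_e}\Bigr)\tilde g~,$$
while $\widetilde{\theta_eg}=\theta_e\tilde g$ for $e\notin S$. By
\eqref{eq:theta}, the polynomial $\widetilde{\cP_\varphi}$ is therefore obtained
from $\Pf\widetilde X$ by a differential operator of order at most $d$ with
polynomial coefficients.

At a point with $x'=a$, the matrix $\widetilde X$ has the same corank as the
Schur complement $G+Z$. This corank is even; suppose it is at least $2d+2$. After
a constant change of basis, $2d+2$ rows of $\widetilde X$ vanish at the point,
and every term of the Pfaffian has at least $d+1$ factors from these rows. So
$\Pf\widetilde X$ vanishes there to order at least $d+1$, and hence
$\widetilde{\cP_\varphi}$ vanishes there. But by \eqref{eq:mono},
$\widetilde{\cP_\varphi}$ is the constant $\pm c$ when $x'=a$. This contradiction
completes the proof.
\eeproof

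\noindent\emph{Proof of Theorem~\ref{thm:ident}.}
Find a $2K$-regular point $a$ by Lemma~\ref{lem:regular}. Theorem~\ref{thm:test}
and \eqref{eq:theta} give polynomially many linear equations in the coefficients
$\varphi_U$, whose solutions are exactly the identities. The coefficients of
these equations are the values of $\theta_U\cP$ at the points $a+\mathbf 1_S$.
Since $\theta_eg=g-g|_{x_e=0}$ for multilinear $g$, each value is an alternating
sum of at most $2^d$ Pfaffians and can be computed in polynomial time. If the
coordinates of $a$ lie in a proper extension of $\F_0$, expand the equations in a
basis of this extension. Gaussian elimination now gives a basis of the space of
identities.
\eeproof

\section{Applications}\label{sec:appl}

\subsection{Pfaffian graphs}\

\noindent\emph{Proof of Theorem~\ref{thm:main}.}
Let $s_e\in\F_2$ record whether the sign of $x_e$ is changed. By \eqref{eq:pf},
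the vector $(s_e)$ is a Pfaffian orientation if and only if, for some
$s_0\in\F_2$, the quadratic polynomial
\begin{equation}\label{eq:orient}
\cro+\sum_{e\in E}s_e\chi_e+s_0
\end{equation}
is an identity of $H$ over $\F_2$. By Theorem~\ref{thm:ident} with $d=2$, this
condition can be turned in polynomial time into a system of linear equations in
$s_0$ and the $s_e$. The graph is Pfaffian exactly when the system has a
solution, and a solution gives an orientation.
\eeproof

\subsection{Three-graphs}\label{sec:3graphs}\

\noindent\emph{Proof of Theorem~\ref{thm:3graphs}.}
Find by exhaustive search a set $C$ of $c$ vertices meeting every edge, and take
the vertex $p$ of Section~\ref{sec:back} in $C$. Root each spanning tree $T$ at
$p$. Every edge of $T$ then has a \emph{tip}, its vertex nearest to $p$. Every
vertex other than $p$ is a non-tip vertex of exactly one edge, its \emph{parent}.

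Let $T_0$ be the subtree formed by $p$ and the edges on the paths from $C$ to
$p$. At most $c-1$ of its edges are parents of vertices in $C$. Any other edge of
$T_0$ is the parent of the tip of some edge $e$ of $T_0$, and this tip is not in
$C$. Since $e$ meets $C$, it is an edge of the first kind. So $T_0$ has at most
$2c-2$ edges. An edge of $T$ outside $T_0$ has its tip in $C$ and its other two
vertices outside $T_0$.

For any subtree $T_0$ containing $C$, let $H(T_0)$ be the graph on the vertices
outside $T_0$ which has an edge $\{i,j\}$ for every edge $\{l,i,j\}$ of $\Gamma$
with $l\in C$. We have shown that the spanning trees of $\Gamma$ are the unions
$T_0\cup M$, where $T_0$ is a subtree containing $C$ with at most $2c-2$ edges
and $M$ is a perfect matching of $H(T_0)$. Conversely, every such union is a
spanning tree.

By \eqref{eq:mv} applied to $T_0$, the product of the $\omega_e$ over $T_0$ is,
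up to sign, the product of the $v_j$ over its vertices $j\neq p$. Modulo these
$v_j$, the two-vector of an edge $e=\{l,i,j\}$ as above is
$\nu_e\,v_i\wedge v_j$, where $i<j$ and $\nu_e=\pm1$. Hence
$$\varepsilon(T_0\cup M)=\nu(T_0)\,(-1)^{\cro(M)}\prod_{e\in M}\nu_e~,$$
with signs $\nu(T_0)$ and $\nu_e$ which are easy to compute. So a choice of signs
for the edges of $\Gamma$ gives all trees a prescribed sign if and only if, for
each $T_0$, a polynomial of the form \eqref{eq:orient} is an identity of
$H(T_0)$. Its coefficients are affine functions over $\F_2$ of the unknown signs.
There are polynomially many subtrees $T_0$, so Theorem~\ref{thm:ident} again
reduces the problem to a linear system of polynomial size.
\eeproof

\subsection{Congruence conditions}\

If $\varphi$ is not an identity, we can also find a perfect matching with
$\varphi(M)\neq0$. Take any edge $e$. Either $\varphi|_{\chi_e=0}$ is not an
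identity of the graph without $e$, or we may put $e$ into $M$ and delete its
ends. Theorem~\ref{thm:ident} tells us which, and we continue with the smaller
graph.

\begin{corollary}
Fix a prime power $m$. Given a graph with integer edge weights $w_e$ and a
residue $c$, one can find in deterministic polynomial time a perfect matching of
weight congruent to $c$ modulo $m$, or decide that there is none.
\end{corollary}

\proof
Let $m$ be a power of the prime $p$. We may assume $0\le w_e<m$. Choose
$0\le c'<m$ with $c+c'\equiv-1\pmod m$. Let $\varphi$ be the coefficient of
$\tau^{m-1}$ in
$$(1+\tau)^{c'}\prod_{e\in E}\Bigl(1+\chi_e\bigl((1+\tau)^{w_e}-1\bigr)\Bigr)~.$$
It has degree at most $m-1$, and $\varphi(M)=\binom{w(M)+c'}{m-1}$. By Lucas's
theorem, this is non-zero modulo $p$ exactly when $w(M)\equiv c\pmod m$.
\eeproof

For $m=2$ the polynomial $\varphi$ is linear, and the decision problem was solved
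by El Maalouly, Steiner and Wulf \cite{ESW}.

\begin{thebibliography}{CGGR}

\bibitem[ASS]{ASS} M.~Agrawal, C.~Saha, N.~Saxena, \emph{Quasi-polynomial
hitting-set for set-depth-$\Delta$ formulas}, Proc. STOC 2013, 321--330.

\bibitem[CMSS]{CMSS} S.~Caracciolo, G.~Masbaum, A.~D.~Sokal, A.~Sportiello,
\emph{A randomized polynomial-time algorithm for the Spanning Hypertree Problem
on $3$-uniform hypergraphs}, arXiv:0812.3593.

\bibitem[CGGR]{CGGR} A.~Chatterjee, S.~Ghosh, R.~Gurjar, R.~Raj,
\emph{Characterizing and testing principal minor equivalence of matrices}, Proc.
STOC 2025.

\bibitem[CG]{CG} W.~H.~Cunningham, J.~F.~Geelen, \emph{The optimal path-matching
problem}, Combinatorica \textbf{17} (1997), 315--337.

\bibitem[ESW]{ESW} N.~El Maalouly, R.~Steiner, L.~Wulf, \emph{Exact matching:
correct parity and FPT parameterized by independence number}, Proc. ISAAC 2023,
LIPIcs \textbf{283}, 28:1--28:18.

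\bibitem[FL]{FL} I.~Fischer, C.~H.~C.~Little, \emph{A characterisation of
Pfaffian near bipartite graphs}, J. Combin. Theory Ser. B \textbf{82} (2001),
175--222.

\bibitem[Ge]{Ge} J.~F.~Geelen, \emph{An algebraic matching algorithm},
Combinatorica \textbf{20} (2000), 61--70.

\bibitem[GdM]{GdM} A.~Goodall, A.~de Mier, \emph{Spanning trees of $3$-uniform
hypergraphs}, Adv. in Appl. Math. \textbf{47} (2011), 840--868.

\bibitem[Ka]{Ka} P.~W.~Kasteleyn, \emph{Graph theory and crystal physics}, in:
Graph Theory and Theoretical Physics, Academic Press, 1967, 43--110.

\bibitem[Li]{Li} C.~H.~C.~Little, \emph{A characterization of convertible
$(0,1)$-matrices}, J. Combin. Theory Ser. B \textbf{18} (1975), 187--208.

\bibitem[Lo1]{Lo1} L.~Lov\'asz, \emph{On determinants, matchings, and random
algorithms}, in: Fundamentals of Computation Theory, Akademie-Verlag, 1979,
565--574.

\bibitem[Lo2]{Lo2} L.~Lov\'asz, \emph{Matching structure and the matching
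lattice}, J. Combin. Theory Ser. B \textbf{43} (1987), 187--222.

\bibitem[MV]{MV} G.~Masbaum, A.~Vaintrob, \emph{A new matrix-tree theorem}, Int.
Math. Res. Not. 2002, no.~27, 1397--1426.

\bibitem[Mc]{Mc} W.~McCuaig, \emph{P\'olya's permanent problem}, Electron. J.
Combin. \textbf{11} (2004), R79.

\bibitem[ML]{ML} A.~A.~A.~Miranda, C.~L.~Lucchesi, \emph{Recognizing
near-bipartite Pfaffian graphs in polynomial time}, Discrete Appl. Math.
\textbf{158} (2010), 1275--1278.

\bibitem[NT]{NT} S.~Norine, R.~Thomas, \emph{Minimally non-Pfaffian graphs}, J.
Combin. Theory Ser. B \textbf{98} (2008), 1038--1055.

\bibitem[PS]{PS} P.~Pant, R.~Singh, \emph{Pfaffian recognition is in
$\mathsf{coRP}$}, arXiv:2610.29817.

\bibitem[RST]{RST} N.~Robertson, P.~D.~Seymour, R.~Thomas, \emph{Permanents,
Pfaffian orientations, and even directed circuits}, Ann. of Math. \textbf{150}
(1999), 929--975.

\bibitem[Th]{Th} R.~Thomas, \emph{A survey of Pfaffian orientations of graphs},
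Proc. ICM 2006, Vol.~III, 963--984.

\bibitem[VY]{VY} V.~V.~Vazirani, M.~Yannakakis, \emph{Pfaffian orientations,
$0$-$1$ permanents, and even cycles in directed graphs}, Discrete Appl. Math.
\textbf{25} (1989), 179--190.

\end{thebibliography}

\end{document}
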